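# GLOBAL EXISTENCE AND SCATTERING FOR THE ENERGY-CRITICAL WAVE EQUATION IN FOUR-DIMENSIONAL DOMAINS

Claude

*Autonomous unpublished manuscript*

## 1. Introduction.

Our aim is to prove large data global existence for the defocusing energy-critical wave equation in smooth domains of $\mathbb R^4$, with no convexity assumption, and scattering outside a star-shaped obstacle. Let $\Omega\subset\mathbb R^4$ be a connected open set, bounded or not, with smooth compact boundary and outer unit normal $\nu$. We consider real solutions of

$$\begin{cases}\Box u+u^3=0,\quad (t,x)\in\mathbb R\times\Omega,\\ Bu|_{\partial\Omega}=0,\\ u(0,\cdot)=f,\quad \partial_tu(0,\cdot)=g,\end{cases}\tag{1.1}$$

where $\Box=\partial_t^2-\Delta$, and $Bu$ is either $u$ (Dirichlet) or $\partial_\nu u$ (Neumann).

The energy space $\mathcal H$ consists of the pairs $(f,g)$ for which $\|\nabla f\|_2+\|f\|_4+\|g\|_2$ is finite, with $f|_{\partial\Omega}=0$ in the Dirichlet case. We write $u[t]=(u(t),u_t(t))$ and $u'=(u_t,\nabla u)$. The energy is

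$$E=\int_\Omega e\,dx,\qquad e=\tfrac12|u'|^2+\tfrac14u^4 .$$

Let $S(I)=L^3(I;L^6(\Omega))$. A *solution* is a weak solution such that $u[t]$ is continuous in $\mathcal H$ and $u\in S(I)$ for every compact interval $I$ in its domain.

**Theorem 1.1.** *For either boundary condition and every $(f,g)\in\mathcal H$, the problem (1.1) has a unique solution on $\mathbb R\times\Omega$.*

We say that $\Omega$ is the exterior of a star-shaped obstacle if $\mathbb R^4\setminus\Omega$ is compact, contains the origin in its interior, and $x\cdot\nu\le0$ on $\partial\Omega$.

**Theorem 1.2.** *Let $\Omega$ be the exterior of a star-shaped obstacle, and impose the Dirichlet condition. Then every solution belongs to $S(\mathbb R)$, and there are solutions $u_\pm$ of the linear Dirichlet-wave equation with*

$$\|u[t]-u_\pm[t]\|_{\mathcal H}\to0,\qquad t\to\pm\infty .$$

Without a boundary, the corresponding results are due to Struwe [21], Grillakis [8], Shatah and Struwe [17], and Bahouri and Shatah [2]. In three dimensions, Smith and Sogge [18] treated the exterior of a strictly convex obstacle. Burq, Lebeau and Planchon [4] handled general domains with the Dirichlet condition, and Burq and Planchon [5] handled the Neumann condition.

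The closest earlier work is that of Blair, Smith and Sogge [3]. They proved scattering outside star-shaped obstacles in three dimensions. In four dimensions they obtained global existence for subcritical powers, and for (1.1) when the data are small. To my knowledge, the large data problem for general domains has remained open since then.

The obstruction lies in the linear theory. The classical proof interpolates a small $L^\infty L^4$ norm with an energy-level $L^pL^q$ estimate in which $p<3$. Such estimates are available under strict convexity assumptions [18], [11]. In general domains some Strichartz estimates fail [10], and in dimension four those of [3] require $1/p+1/q\le1/2$. At the energy level this means $p\ge3$, so there is nothing to interpolate with.

The proof has two parts. The first follows Keel, Smith and Sogge [12]. Their basic estimate is for the energy of the Einstein cylinder, whose time translation pulls back to $\frac12(\partial_t+K)$, where

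$$K=(t^2+|x|^2)\,\partial_t+2t\,x\cdot\nabla .$$

As in the work of Morawetz [15], a star-shaped boundary contributes a term of the right sign. We use this conformal energy with two choices of vertex. With the vertex inside the obstacle, it gives decay of the $L^4$ norm. With the vertex at a possible singularity on $\partial\Omega$, it shows that the $L^4$ norm cannot concentrate, because there every smooth domain is star-shaped up to an error $x\cdot\nu=O(|x|^2)$. Nonconcentration results of this kind were proved in three dimensions in [18], [4], [5].

The second part is the main new point: on short time intervals, nonconcentration suffices even at the endpoint $p=3$. For a finite energy solution of the linear boundary value problem with $\Box u\in L^1L^2$, put

$$N(u;I)=\sup_{t\in I}\big(\|u'(t)\|_2+\|u(t)\|_4\big)+\|\Box u\|_{L^1(I;L^2)} .$$

**Theorem 1.3.** *For either boundary condition,*

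$$\|u\|_{S(I)}\le C\,N(u;I),\qquad |I|\le1.\tag{1.2}$$

*Moreover, given $\varepsilon>0$ there is $\delta>0$ with the following property. For every $\rho>0$ there is $\tau>0$ such that the conditions*

$$N(u;I)\le1,\qquad |I|\le\tau,\qquad \sup_{t\in I,\ x\in\mathbb R^4}\|u(t)\|_{L^4(\Omega\cap B(x,\rho))}\le\delta\tag{1.3}$$

*imply $\|u\|_{S(I)}\le\varepsilon$.*

The inequality (1.2) is due to [3]. For the second assertion we decompose a wave according to its angle $\theta$ with the boundary, and estimate each piece on time intervals of length $\theta$. This decomposition and time scale come from Smith and Sogge [20] and from [3]. When $1/p+1/q=1/2$, each interval contributes $O(\theta)$ to the $p$-th power of the norm. The total is $O(1)$ on a unit interval, but only $O(|I|+\theta)$ on $I$. Thus nearly glancing waves are small for short times, while the remaining waves satisfy estimates that leave room for interpolation. We give a direct proof, by transferring a mixed norm estimate from $\mathbb R^4$.

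Sections 2 and 3 contain the conformal estimates, and Sections 4–6 prove Theorem 1.3. Theorems 1.1 and 1.2 are proved in Sections 7 and 8. The local theory, which uses only (1.2), is collected in Section 9.

## 2. The conformal identity.

In Sections 2 and 3 we compute as though $u$ were of class $H^2$. This is justified at the end of Section 9.

Let $r=|x|$ and $\omega=x/r$. Set $\nabla^\perp u=\nabla u-\omega u_r$ and

$$\ell=\tfrac12(|\nabla u|^2-u_t^2)+\tfrac14u^4 .$$

For any vector $Y$, the boundary condition gives

$$\nu\cdot\big(\ell\,Y-(Y\cdot\nabla u)\nabla u\big)=(\nu\cdot Y)\,b\quad\text{on }\partial\Omega,\tag{2.1}$$

where $b=-\frac12(\partial_\nu u)^2$ in the Dirichlet case and $b=\ell$ in the Neumann case.

For $\rho\ge0$, the quantity $\mathcal E_\rho(t)=\int_{\Omega\cap\{r<t+\rho\}}e\,dx$ is nondecreasing in $t>0$. Write $\Omega_t=\Omega\cap\{r<t\}$ and $\bar u(x)=u(|x|,x)$. The flux through the cone $r=t$ is

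$$\mathcal F(s,T)=\mathcal E_0(T)-\mathcal E_0(s)=\int_{\Omega_T\setminus\Omega_s}\big(\tfrac12|\nabla\bar u|^2+\tfrac14\bar u^4\big)\,dx,\tag{2.2}$$

and $|\nabla\bar u|^2=(u_t+u_r)^2+|\nabla^\perp u|^2$.

Multiplying the equation by $Mu=Ku+3tu$ gives

$$\partial_tQ+\operatorname{div}\mathcal P+\tfrac12t\,u^4=0,\tag{2.3}$$

where

$$Q=u_t\,Mu+(t^2+r^2)\ell-\tfrac32u^2,\qquad \mathcal P=2t\,\ell\,x-(Mu)\nabla u .$$

By (2.1), $\nu\cdot\mathcal P=2t(x\cdot\nu)b$ on $\partial\Omega$. Up to a divergence, $Q$ is a sum of nonnegative terms. Indeed, with $v=u_r+3u/(2r)$,

$$\begin{aligned}Q+\operatorname{div}\Big(\frac{3(t^2+r^2)}{4r^2}u^2x\Big)={}&\tfrac14(t+r)^2(u_t+v)^2+\tfrac14(t-r)^2(u_t-v)^2\\&+\tfrac12(t^2+r^2)\Big(|\nabla^\perp u|^2+\frac{3u^2}{4r^2}+\frac{u^4}2\Big).\end{aligned}\tag{2.4}$$

**Proposition 2.1.** *Let $u$ be a solution on $[s,T]$, where $0<s\le T/2$. Assume one of the following:*

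(a) *$0\in\Omega$ and $T<\operatorname{dist}(0,\partial\Omega)$;*

(b) *$0\in\partial\Omega$ and $T$ is sufficiently small, depending on $\Omega$;*

(c) *$\Omega$ is the exterior of a star-shaped obstacle contained in $\{r<s\}$, with the Dirichlet condition.*

*Let $\kappa=1$ in case (b) and $\kappa=0$ otherwise. Then, with $C=C(\Omega,E)$,*

$$\int_{\Omega_T}u(T,x)^4\,dx\le C\big(s^2/T^2+\mathcal F(s,T)^{1/2}+\kappa T\big).\tag{2.5}$$

**Proof.** Write $\mathcal F=\mathcal F(s,T)\le E$. Integrating (2.3) over the truncated cone yields

$$\int_{\Omega_T}Q(T)\le\int_{\Omega_s}Q(s)+\int_{\Omega_T\setminus\Omega_s}\big(2r^2\bar u_r^2+3r\bar u\bar u_r-\tfrac32\bar u^2\big)\,dx-\mathcal B,$$

where

$$\mathcal B=\int_s^T\!\!\int_{\partial\Omega\cap\{r<t\}}2t\,(x\cdot\nu)\,b\,dS\,dt .$$

By Hölder's inequality, the first term on the right is $O(s^2)$. Likewise (2.2) gives

$$\int_{\Omega_T\setminus\Omega_s}\big(T^2|\nabla\bar u|^2+\bar u^2\big)\,dx\lesssim T^2\mathcal F^{1/2},\tag{2.6}$$

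which bounds the second term. In case (a) we have $\mathcal B=0$. In case (c) we have $\mathcal B\ge0$, since $x\cdot\nu\le0$ and $b\le0$.

In case (b), let $\pi$ be the nearest point projection onto $\partial\Omega$, and set

$$Y=2t\,\big(\pi(x)\cdot\nu(\pi(x))\big)\,\nu(\pi(x)).$$

The function $x\cdot\nu(x)$ on $\partial\Omega$ vanishes to second order at the origin. Hence $|Y|\lesssim t^3$ and $|\nabla_{t,x}Y|\lesssim t^2$ in the cone. Multiplying the equation by $Y\cdot\nabla u$ gives

$$\partial_t(u_t\,Y\cdot\nabla u)+\operatorname{div}\big(\ell\,Y-(Y\cdot\nabla u)\nabla u\big)=O(t^2e).$$

Integrate this over the truncated cone. By (2.1), the contribution of $\partial\Omega$ is exactly $\mathcal B$. The flux density through $r=t$ is

$$(Y\cdot\omega)\big(\tfrac12(u_t+u_r)^2-\tfrac12|\nabla^\perp u|^2-\tfrac14u^4\big)+(u_t+u_r)\,Y\cdot\nabla^\perp u,$$

whose absolute value is at most $CT^3$ times the integrand in (2.2). The remaining terms are $O(T^3E)$. Therefore $|\mathcal B|\lesssim T^3$.

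It remains to integrate the divergence in (2.4) over $\Omega_T$ at time $T$. The sphere $r=T$ contributes $\frac32T\int_{\Omega\cap\{r=T\}}\bar u^2\,dS$. The dilates by $1/T$ of the sets $\Omega\cap\{T/2<r<T\}$ are uniformly Lipschitz, so the trace inequality bounds this contribution by the left side of (2.6).

The boundary $\partial\Omega$ contributes only in the Neumann case of (b). Since $|x\cdot\nu|\lesssim r^2$ and $H^1$ functions have traces in $L^3(\partial\Omega)$, its contribution is at most

$$CT^2\int_{\partial\Omega\cap\{r<T\}}u^2\,dS\lesssim T^3\|u(T)\|^2_{L^3(\partial\Omega)}\lesssim T^3 .$$

The right side of (2.4) is at least $T^2u^4/4$, and (2.5) follows. $\square$

## 3. Nonconcentration and decay.

We reverse time, so that a possible singularity is approached as $t\downarrow0$.

**Proposition 3.1.** *Let $u$ be a solution on $(0,T_0]$. For every $\delta>0$ there are $\rho,t_1>0$ such that $\|u(t)\|_{L^4(\Omega\cap B(x,\rho))}\le\delta$ for all $x$ and all $0<t\le t_1$.*

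**Proof.** Fix $x_0\in\overline\Omega$ and take it as the origin. Since $\mathcal E_0$ is monotone, $\mathcal F(0+,t)\to0$ as $t\to0$. Letting $s\to0$ in (2.5), we find that $\int_{\Omega_t}u(t)^4\to0$. For $t\le t_1$, monotonicity also gives

$$\mathcal E_\rho(t)-\mathcal E_0(t)\le\big(\mathcal E_\rho(t_1)-\mathcal E_0(t_1)\big)+\mathcal F(0+,t_1).$$

The right side is small if we choose first $t_1$ and then $\rho$ small. Thus the required bound holds on some ball centered at $x_0$, for all small $t$.

By finite propagation speed for the energy, it also holds on the complement of a large ball, for all $t\le T_0$. A finite covering and its Lebesgue number finish the proof. $\square$

**Proposition 3.2.** *In the setting of Theorem 1.2, let $u$ be a solution on $[0,\infty)$. Then $\|u(t)\|_4\to0$ as $t\to\infty$, and for every $R$*

$$\int_0^\infty\!\!\int_{\Omega\cap\{r<R\}}(e+u^2)\,dx\,dt<\infty.\tag{3.1}$$

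**Proof.** Given $\varepsilon>0$, choose $s$ so large that the obstacle lies in $\{r<s\}$ and the data have energy at most $\varepsilon$ in $\{r\ge s\}$. Translate time so that the data are given at $t=s$. Then $\mathcal F(s,T)\le\varepsilon$, and the energy in $\{r\ge T\}$ at time $T$ is at most $\varepsilon$. Case (c) of Proposition 2.1 shows that $\limsup\|u(T)\|_4^4\lesssim\varepsilon^{1/2}$.

For (3.1) we use a standard variant of Morawetz's multiplier (see [14]), namely $au_r+\frac{3a}{2r}u$ with $a=r/(1+r)$. It gives

$$\begin{aligned}\iint\Big[\tfrac12a_r(u_t^2+u_r^2)&+\Big(\frac ar-\frac{a_r}2\Big)|\nabla^\perp u|^2-\tfrac34\Delta\Big(\frac ar\Big)u^2+\Big(\frac{3a}{4r}-\frac{a_r}4\Big)u^4\Big]dx\,dt\\&-\iint_{\partial\Omega}\frac a{2r}(x\cdot\nu)(\partial_\nu u)^2\,dS\,dt=-\Big[\int u_t\Big(au_r+\frac{3a}{2r}u\Big)dx\Big]_0^T .\end{aligned}$$

The four coefficients in the first integral are positive, and the boundary term is nonnegative. By Hardy's inequality the right side is $O(E)$. $\square$

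## 4. Estimates in the absence of a boundary.

Near a given boundary point we use normal coordinates

$$x=\Phi(z,y)=\gamma(y)+z\,n(y),\qquad (z,y)\in\mathcal O=\{|z|<c_0,\ |y|<c_0\}\subset\mathbb R\times\mathbb R^3 .$$

Here $\gamma$ parametrizes $\partial\Omega$ and $n=-\nu$, so $z>0$ corresponds to $\Omega$. We take $c_0$ so small that $\Phi$ is a diffeomorphism near $\overline{\mathcal O}$ and $|n(y)-n(y')|\le1/100$.

Modulo first order terms, the Euclidean operator $\Box$ becomes

$$P_+=\partial_t^2-\partial_z^2-\partial_jg^{jk}(z,y)\partial_k,$$

where $\partial_j=\partial/\partial y_j$ and repeated indices are summed. Extend $g^{jk}$ from $\mathcal O$ to a smooth positive definite matrix on $\mathbb R^4$ that is constant outside a compact set. We write $P$ for the operator with $g^{jk}(|z|,y)$ in place of $g^{jk}(z,y)$. Its coefficients, and all their $y$-derivatives, are Lipschitz.

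For an interval $J$ with $|J|\le1$, set

$$N_J(w)=\|w'\|_{L^\infty(J;L^2)}+\|Pw\|_{L^1(J;L^2)},$$

and define $N_J^+$ in the same way with $P_+$. The energy inequality states that

$$N_J(w)\lesssim\inf_{t\in J}\|w'(t)\|_2+\|Pw\|_{L^1(J;L^2)}.\tag{4.1}$$

From now on, $2<p\le4$ and $1/p+1/q=1/2$. We let $Z$ denote one of the following spaces, with the indicated exponent $\sigma\in(0,1)$:

$$Z=L^p_tL^q_yL^2_z,\quad\sigma=2/p;\qquad\qquad Z=L^{10/3}_{t,y,z},\quad\sigma=1/2.\tag{4.2}$$

**Lemma 4.1.** *If $\mu\ge1$ and $\hat f$ is supported in $|\xi|\le2\mu$, then*

$$\|(e^{\pm it|D|}f)\circ\Phi\|_{Z([-1,1]\times\mathcal O)}\lesssim\mu^\sigma\|f\|_2 .$$

**Proof.** For $L^{10/3}$ this is the usual Strichartz estimate [13]. In the other case, by summing dyadic pieces and using Bernstein's inequality for $|\xi|\lesssim1$, we may assume $|\xi|\approx\mu$. Let

$$K_\mu(t,x)=\int e^{i(x\cdot\xi+t|\xi|)}\phi(|\xi|/\mu)\,d\xi,\qquad\phi\in C_0^\infty(0,\infty).$$

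We claim that, for fixed $y,y'$, the operator on $L^2(-c_0,c_0)$ with kernel $K_\mu(t,\Phi(z,y)-\Phi(z',y'))$ has norm

$$O(\mu^2|t|^{-1}).\tag{4.3}$$

This is an $L^1_yL^2_z\to L^\infty_yL^2_z$ bound. Interpolating it with the $L^2$ bound gives the norm $O((\mu^2/|t|)^{2/p})$ from $L^{q'}_yL^2_z$ to $L^q_yL^2_z$. The lemma then follows from the $TT^*$ argument and the Hardy–Littlewood–Sobolev inequality.

To prove (4.3), write $\Phi(z,y)-\Phi(z',y')=d\,\mathbf e$ with $d\ge0$ and $|\mathbf e|=1$. Note that $d\gtrsim|z-z'|$. We use the standard bound

$$|K_\mu|\le C_N\,\mu^4(1+\mu|t|)^{-3/2}\big(1+\mu\,|d-|t||\big)^{-N}.\tag{4.4}$$

If $\mu|t|\le1$, or in the region $d/|t|\notin[2/3,3/2]$, the last factor may be replaced by $(1+\mu|z-z'|)^{-N}$. Schur's test then gives (4.3).

In the remaining region we insert smooth cutoffs in $d/|t|$ and in $\mathbf e\cdot n$. With $n=n(y)$ and $n'=n(y')$, we have

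$$\partial_zd=\mathbf e\cdot n,\qquad\partial_{z'}d=-\mathbf e\cdot n',\qquad\partial_z\partial_{z'}d=-\frac{n\cdot n'-(\mathbf e\cdot n)(\mathbf e\cdot n')}d .$$

Where $|\mathbf e\cdot n|\ge1/2$, both first derivatives are bounded away from zero. Since $d$ is convex in each variable, (4.4) and Schur's test give the bound $\mu^3(\mu|t|)^{-3/2}$, which suffices.

Where $|\mathbf e\cdot n|\le3/4$, we have $|\partial_z\partial_{z'}d|\approx|t|^{-1}$. In polar coordinates,

$$K_\mu=\mu^4\sum_\pm\int e^{i\mu\varrho(t\pm d)}A_\pm(\mu\varrho d)\,\phi(\varrho)\varrho^3\,d\varrho,$$

where $A_\pm$ are symbols of order $-3/2$. Fix $\varrho$ and rescale $z,z'$ by $|t|$. The phase $d/|t|$ then has bounded derivatives and a mixed derivative bounded away from zero, and the kernel is supported within a bounded distance of the diagonal.

Hörmander's theorem [9] states that a one-dimensional oscillatory integral operator with such a phase, a smooth compactly supported amplitude, and frequency $\Lambda$ has $L^2$ norm $O(\Lambda^{-1/2})$. We apply it on unit squares with $\Lambda\approx\mu|t|$. The resulting bound is

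$$\mu^4(\mu|t|)^{-3/2}\,|t|\,(\mu|t|)^{-1/2}=\mu^2|t|^{-1}.\qquad\square$$

Fix $\chi_1\in C_0^\infty(\mathcal O)$, even in $z$. Fix also a smooth radial function $\tilde\varphi$, supported in $1/4\le|\xi|\le4$ and equal to one for $1/2\le|\xi|\le2$. In the variables $(z,y)$, put

$$R_\lambda v=\tilde\varphi(D/\lambda)(\chi_1v).$$

**Lemma 4.2.** *For $\lambda\ge1$ and $v\in C(J;\dot H^1)$, we have $\|R_\lambda v\|_{Z(J\times\mathbb R^4)}\lesssim\lambda^{\sigma-1}N_J^+(v)$.*

**Proof.** Let $N_J^+(v)=1$ and $V=(\chi_1v)\circ\Phi^{-1}$. Then $V'$ is bounded in $L^\infty L^2$ and $\Box V$ is bounded in $L^1L^2$. Let $V=\sum_{\mu\ge1}V_\mu$ be its Euclidean Littlewood–Paley decomposition.

Choose $\chi_2\in C_0^\infty(\mathcal O)$ equal to one on $\operatorname{supp}\chi_1$, and set $v_\mu=\chi_2\,(V_\mu\circ\Phi)$. Then $\chi_1v=\sum v_\mu$. Lemma 4.1 and Duhamel's formula give

$$\|v_\mu\|_Z+\mu^{-1}\|\nabla v_\mu\|_Z\lesssim\mu^{\sigma-1}.$$

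Since $Z$ is translation invariant, it follows that $\|\tilde\varphi(D/\lambda)v_\mu\|_Z\lesssim\min(1,\mu/\lambda)\,\mu^{\sigma-1}$. Summing in $\mu$ proves the lemma, because $0<\sigma<1$. $\square$

## 5. Estimates at a fixed angle.

Let $\xi=(\zeta,\eta)$ be dual to $(z,y)$. Fix a dyadic $\lambda\ge2$, and let $\theta_\lambda$ be the least dyadic number that is at least $\lambda^{-1/3}$. For dyadic $\theta\in[\theta_\lambda,2]$ and $k=2,4$, define

$$\Sigma_k=\{\lambda/k\le|\xi|\le k\lambda,\quad \theta\lambda/k\le|\zeta|\le k\theta\lambda\},$$

omitting the lower bound on $|\zeta|$ when $\theta=\theta_\lambda$. Throughout this section,

$$|J|\le\min(\theta,1),\qquad h=A(\theta/\lambda)^{1/2},\qquad H=J\times\{|z|\le h\},$$

where $A$ is a large constant fixed in the next proof. Note that $h\theta\lambda\ge A$.

The first lemma expresses the fact that a wave at angle $\theta$ crosses the layer $|z|\le h$ in time $h/\theta$.

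**Lemma 5.1.** *If $W$ is real and its spatial Fourier transform is supported in $\Sigma_4$, then*

$$\|\partial_zW\|_{L^2(H)}+\theta\lambda\|W\|_{L^2(H)}\lesssim(h\theta)^{1/2}N_J(W).\tag{5.1}$$

*The same bound holds with $N_J^+$ in place of $N_J$.*

**Proof.** Normalize $N_J(W)=1$. Then $\|W(t)\|_2\lesssim\lambda^{-1}$ and $\|\partial_zW(t)\|_2\lesssim\theta$. If $\theta=\theta_\lambda$, then $h\approx A\theta^2$, and (5.1) follows by integrating these bounds over $J$.

Otherwise let $a(z)=\arctan(z/h)$ and $X=a\,\partial_zW+\frac12a_zW$, so that $\|X(t)\|_2\lesssim\theta$. Integration by parts gives

$$\int(PW)X=\frac d{dt}\int W_tX+\int\Big(a_z|\partial_zW|^2-\tfrac14a_{zzz}W^2-\tfrac12a\,(\partial_zg^{jk})\,\partial_jW\,\partial_kW\Big).$$

The coefficients are Lipschitz and $|J|\le\theta$. Hence

$$\int_J\!\int\big(a_z|\partial_zW|^2-\tfrac14a_{zzz}W^2\big)\lesssim\theta.\tag{5.2}$$

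Because $|\zeta|\approx\theta\lambda$, the function $W$ is the convolution in $z$ of $\partial_zW$ with a kernel bounded by $C_N(1+\theta\lambda|z|)^{-N}$. The weight $a_z=h^{-1}(1+z^2/h^2)^{-1}$ varies on the larger scale $h$. Thus, uniformly in $A\ge1$,

$$\int a_zW^2\lesssim(\theta\lambda)^{-2}\int a_z|\partial_zW|^2.\tag{5.3}$$

Since $|a_{zzz}|\lesssim h^{-2}a_z$, the second term in (5.2) can be absorbed once $A$ is large. Finally $a_z\ge1/(2h)$ on $H$, so (5.2) and (5.3) yield (5.1). The proof for $P_+$ is identical. $\square$

We can now transfer Lemma 4.2 from $P_+$ to $P$.

**Proposition 5.2.** *Suppose that $W$ is real, is odd or even in $z$, and has spatial Fourier transform supported in $\Sigma_2$. Then*

$$\|R_\lambda W\|_{Z(J\times\mathbb R^4)}\lesssim\lambda^{\sigma-1}N_J(W).\tag{5.4}$$

**Proof.** Let $N_J(W)=1$. Choose a smooth $\psi_0$ that vanishes for $z\le-1$ and satisfies $\psi_0(z)+\psi_0(-z)=1$. Put $\psi(z)=\psi_0(z/h)$. Let

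$$\Pi=\tilde\varphi(D/\lambda)\,\tilde\beta(D_z/\theta\lambda),$$

with $\tilde\beta$ even, be a multiplier equal to one on $\Sigma_2$ and supported in $\Sigma_4$. If $w=\Pi(\psi W)$, then $W(z)=w(z)\pm w(-z)$. As $R_\lambda$ commutes with reflection, it suffices to estimate $R_\lambda w$.

We have $\|w'(t)\|_2\lesssim1$ and

$$P_+w=\Pi(\psi PW)+[P_+,\Pi](\psi W)+\Pi G,\tag{5.5}$$

where

$$G=\psi\,(P_+-P)W-2\psi_z\,\partial_zW-\psi_{zz}W .$$

The convolution kernel $\mathcal K$ of $\Pi$ satisfies

$$|\partial_y^\alpha\mathcal K|\le C_{\alpha,N}\,\theta\lambda^{4+|\alpha|}(1+\theta\lambda|z|+\lambda|y|)^{-N}.$$

The kernel of $[g^{jk},\Pi]$ contains the additional factor $g^{jk}(z,y)-g^{jk}(z',y')$. Schur's test therefore gives

$$\|[P_+,\Pi]\|_{L^2\to L^2}\lesssim\lambda/\theta.\tag{5.6}$$

Since $\|W(t)\|_2\lesssim\lambda^{-1}$ and $|J|\le\theta$, the first two terms on the right of (5.5) are bounded in $L^1(J;L^2)$. Lemma 4.2 controls their contribution to $R_\lambda w$, and that of the Cauchy data.

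Next, $P_+=P$ for $z>0$, so $G$ is supported in $H$. There the coefficients of $P_+-P$ are $O(h)$. By Bernstein's inequality in $y$, the identity $h\lambda^2=A^2\theta\lambda/h$, and Lemma 5.1,

$$\|G\|_{L^2(H)}\lesssim(h\lambda^2+h^{-2})\|W\|_{L^2(H)}+h^{-1}\|\partial_zW\|_{L^2(H)}\lesssim(\theta/h)^{1/2}.\tag{5.7}$$

Let $v$ be any solution of $P_+v=0$ with unit energy, and put $\widetilde W=\Pi\,\partial_tv$. The equation for $v$ gives $\|\widetilde W'(t)\|_2\lesssim\lambda$. Together with (5.6), this shows that $N_J^+(\widetilde W)\lesssim\lambda$. By Lemma 5.1,

$$\|\Pi\,\partial_tv\|_{L^2(H)}\lesssim(h/\theta)^{1/2}.\tag{5.8}$$

Let $\mathcal S(t)$ be the sine propagator of $P_+$. The dual form of (5.8) says that, for any $F$ supported in $H$, the free wave $\int_J\mathcal S(t-s)\Pi F(s)\,ds$ has energy norm at most $C(h/\theta)^{1/2}\|F\|_{L^2(H)}$. Lemma 4.2 then gives

$$\Big\|R_\lambda\int_J\mathcal S(t-s)\Pi F(s)\,ds\Big\|_Z\lesssim\lambda^{\sigma-1}(h/\theta)^{1/2}\|F\|_{L^2(H)}.$$

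The Christ–Kiselev lemma [7] states that a Banach space valued integral operator bounded from $L^2_t$ to $L^p_t$, with $p>2$, remains bounded when its kernel is restricted to $s<t$. Each space in (4.2) has time exponent greater than two. So the last estimate also holds for the retarded integral. Taking $F=G$ and using (5.7) completes the proof. $\square$

## 6. Short time estimates.

We shall use two standard inequalities. The first is the commutator estimate of Coifman and Meyer, in its square function form. If $\beta\in C_0^\infty(\mathbb R^d\setminus\{0\})$ and $a$ is Lipschitz, then

$$\sum_{\mu\ \mathrm{dyadic}}\mu^2\big\|[\beta(D/\mu),a]f\big\|_2^2\le C\|\nabla a\|_\infty^2\|f\|_2^2.\tag{6.1}$$

This follows from the $T(1)$ theorem for square functions [6]. Indeed, the operators $\mu[\beta(D/\mu),a]$ have the standard kernel bounds at scale $1/\mu$. They map $1$ to Littlewood–Paley pieces of $\nabla a\in L^\infty$, which satisfy the Carleson condition.

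The second is the embedding $\dot B^{1/2-1/q}_{2,q}(\mathbb R)\subset L^q(\mathbb R)$ for $2<q<\infty$ (see [16]). If $\hat f_\mu$ is supported in $|\zeta|\approx\mu$, it gives

$$\Big\|\sum_\mu f_\mu\Big\|_{L^q(\mathbb R)}^q\lesssim\sum_\mu\mu^{q/p}\|f_\mu\|_{L^2(\mathbb R)}^q.\tag{6.2}$$

By Bernstein's inequality, the lowest term may instead have Fourier support in $|\zeta|\lesssim\mu$.

Now let $N(u;I)\le1$ and $|I|\le1$. Take a finite partition of unity on $\overline\Omega$ in which one function vanishes near $\partial\Omega$, while the others are supported in coordinate patches and have zero normal derivative on $\partial\Omega$.

For the first function $\chi$, let $U=\chi u$, viewed as a function on $I\times\mathbb R^4$. Then $U'$ is bounded in $L^\infty L^2$ and $\Box U$ is bounded in $L^1L^2$.

For each of the others, let $U$ be the extension of $(\chi u)\circ\Phi$ that is odd in $z$ in the Dirichlet case and even in the Neumann case. The boundary condition ensures that $PU$ has no singular part on $z=0$. Hence $N_I(U)\lesssim1$. We choose $\chi_1=1$ near the support of $U$.

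Write $U=\sum U_\lambda$ for a Littlewood–Paley decomposition by radial multipliers $\varphi_\lambda$ supported in $\lambda/2\le|\xi|\le2\lambda$. For the interior piece we use all dyadic $\lambda$. For the boundary pieces we use $\lambda\ge1$, with all low frequencies included in $U_1$.

**Proposition 6.1.** *For each such $U$ there are numbers $a_\lambda$, with $\sum a_\lambda^2\lesssim1$, such that*

$$\|U_\lambda\|_{L^p(I;L^q)}\lesssim\lambda^{3/p-1}a_\lambda,\qquad p=\tfrac{12}5,\ 3,\ 4.\tag{6.3}$$

*Moreover, for every $0<\theta_0\le1$,*

$$\lambda^{1/4}\|U_\lambda\|_{L^4(I\times\mathbb R^4)}\le C(|I|+\theta_0)^{1/4}+C_{\theta_0}\big(\lambda^{-1}\|U_\lambda\|_{L^\infty(I\times\mathbb R^4)}\big)^{1/6}.\tag{6.4}$$

**Proof.** For the interior piece, the Strichartz estimates in $\mathbb R^4$ give (6.3), and also $\|U_\lambda\|_{L^{10/3}}\lesssim\lambda^{-1/2}$. Then (6.4) follows from

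$$\|F\|_{L^4}\le\|F\|_{L^{10/3}}^{5/6}\|F\|_{L^\infty}^{1/6}.\tag{6.5}$$

Consider a boundary piece, and set $a_\lambda=N_I(U_\lambda)+\lambda^{-1}$. We have the identity

$$\partial_j[\varphi_\lambda,g^{jk}]\partial_kU=[\partial_j\varphi_\lambda,g^{jk}]\partial_kU-(\partial_jg^{jk})\varphi_\lambda\partial_kU .$$

By (6.1), it implies $\sum_\lambda\|[P,\varphi_\lambda]U(t)\|_2^2\lesssim1$. The energy inequality from a fixed initial time and Minkowski's inequality now give $\sum a_\lambda^2\lesssim1$. For $\lambda=1$, both assertions follow from Bernstein's inequality.

Fix $\lambda\ge2$. Using even dyadic multipliers $\beta_\theta(D_z)$, write $W=U_\lambda=\sum_\theta W_\theta$, where $\theta_\lambda\le\theta\le2$ and $W_\theta$ has Fourier support in the corresponding set $\Sigma_2$. Each $W_\theta$ is the convolution of $U$ with a rapidly decreasing kernel of scale $O(\lambda^{-2/3})$. Consequently,

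$$W_\theta-R_\lambda W_\theta=\tilde\varphi(D/\lambda)\big((1-\chi_1)W_\theta\big)$$

is $O(\lambda^{-10})$ in $Z$. Proposition 5.2 therefore gives

$$\|W_\theta\|_{Z(J\times\mathbb R^4)}\lesssim\lambda^{\sigma-1}\big(N_J(W_\theta)+\lambda^{-2}\big),\qquad J\subset I,\quad|J|\le\theta.\tag{6.6}$$

If $\theta\le|I|$, let $\mathcal J_\theta$ be a partition of $I$ into intervals of length between $\theta/2$ and $\theta$. Otherwise let $\mathcal J_\theta=\{I\}$. We claim that, for $0<\theta_0\le2$,

$$\sum_{\theta\le\theta_0}\theta\sum_{J\in\mathcal J_\theta}\big(N_J(W_\theta)+\lambda^{-2}\big)^p\lesssim(|I|+\theta_0)\,a_\lambda^p.\tag{6.7}$$

To see this, note that

$$[P,\beta_\theta]W=[\beta_\theta,g^{jk}]\partial_j\partial_kW+[\beta_\theta,\partial_jg^{jk}]\partial_kW .$$

Set $c_\theta(t)=\|W_\theta'(t)\|_2+\theta\|[P,\beta_\theta]W(t)\|_2$. Apply (6.1) in the variable $z$ with $\mu=\theta\lambda$, and use Schur's test for the single term $\theta=\theta_\lambda$. This gives

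$$\sum_\theta c_\theta(t)^2\lesssim\|W'(t)\|_2^2\le a_\lambda^2.\tag{6.8}$$

When $\theta\le|I|$, the inequality (4.1) yields

$$N_J(W_\theta)\lesssim\theta^{-1}\int_Jc_\theta\,dt+\|PW\|_{L^1(J;L^2)}.$$

By Hölder's inequality,

$$\theta\sum_{J\in\mathcal J_\theta}N_J(W_\theta)^p\lesssim\int_Ic_\theta^p\,dt+\theta a_\lambda^p .$$

When $\theta>|I|$, (4.1) and (6.8) give $N_I(W_\theta)\lesssim a_\lambda$, so the same bound holds.

We now sum over $\theta\le\theta_0$, using (6.8) and $p\ge2$. The terms $\lambda^{-2}$ contribute at most $C(|I|\log\lambda+\theta_0)\lambda^{-2p}$. This proves (6.7).

Apply (6.2) in $z$ and integrate in $y$. Since $p\le q$, we may then use (6.6) and (6.7) to get

$$\Big\|\sum_{\theta\le\theta_0}W_\theta\Big\|_{L^p(I;L^q)}^p\lesssim\sum_{\theta\le\theta_0}\theta\lambda\,\|W_\theta\|^p_{L^p_tL^q_yL^2_z}\lesssim\lambda^{3-p}(|I|+\theta_0)\,a_\lambda^p.\tag{6.9}$$

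With $\theta_0=2$ this is (6.3). With $p=4$ it bounds the angles $\theta\le\theta_0$ by the first term of (6.4).

For $\theta>\theta_0$, the number of pairs $(\theta,J)$ is bounded in terms of $\theta_0$. Thus (6.6) gives $\|W_\theta\|_{L^{10/3}}\le C_{\theta_0}\lambda^{-1/2}$. Since $\|W_\theta\|_\infty\lesssim\|W\|_\infty$, the inequality (6.5) bounds these angles by the second term of (6.4). $\square$

**Proof of Theorem 1.3.** Let $m=\sup_\lambda\lambda^{1/4}\|U_\lambda\|_{L^4(I\times\mathbb R^4)}$. As in the refined Sobolev inequalities used in [1], we can extract this supremum from the sum over frequencies. By Hölder's inequality and (6.3),

$$\begin{aligned}\|U\|_{L^3L^6}^3=\|U^3\|_{L^1L^2}&\le6\sum_{\lambda_1\le\lambda_2\le\lambda_3}\|U_{\lambda_1}\|_{L^{12/5}L^{12}}\|U_{\lambda_2}\|_{L^3L^6}\|U_{\lambda_3}\|_{L^4L^4}\\&\lesssim m\sum_{\lambda_1\le\lambda_2}(\lambda_1/\lambda_2)^{1/4}a_{\lambda_1}a_{\lambda_2}\lesssim m .\end{aligned}$$

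Since $m\lesssim1$ by (6.3), this proves (1.2).

It remains to make $m$ small under (1.3). Split the convolution defining $U_\lambda$ at distance $c\rho$. Hölder's inequality and the decay of the kernel give

$$\lambda^{-1}\|U_\lambda\|_\infty\lesssim\delta+(\lambda\rho)^{-1}.$$

Let $\lambda_0=(\delta\rho)^{-1}$. For $\lambda\ge\lambda_0$ we use (6.4). For $\lambda<\lambda_0$ we use only $\|U_\lambda\|_{L^\infty L^4}\lesssim1$. The result is

$$m\le C(\tau+\theta_0)^{1/4}+C_{\theta_0}\delta^{1/6}+C(\lambda_0\tau)^{1/4}.$$

Choose $\theta_0$ and then $\delta$, both depending only on $\varepsilon$. Finally choose $\tau$, depending also on $\rho$. $\square$

## 8 will use the next section, so we first complete the existence proof.

## 7. Global existence.

Suppose that the solution furnished by Proposition 9.1 is not global. After translating time, and reversing it if necessary, we obtain a solution on $(0,T_0]$ with

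$$\|u\|_{S((0,t_1])}=\infty\quad\text{for every }0<t_1\le T_0.\tag{7.1}$$

By conservation of energy there is $L\ge1$ such that $\|u'(t)\|_2+\|u(t)\|_4\le L-1$ for all $t$. Let $\delta$ correspond to $\varepsilon=1/(2L)$ in Theorem 1.3. Take $\rho$ and $t_1$ from Proposition 3.1, and decrease $t_1$ so that $t_1\le\tau$.

Let $I=[t,t_1]$ with $t>0$. If $\|u\|_{S(I)}\le1$, then $\|u^3\|_{L^1L^2}\le1$, so $u/L$ satisfies (1.3). Theorem 1.3 then improves the bound to $\|u\|_{S(I)}\le1/2$.

By continuity in $t$, we have $\|u\|_{S([t,t_1])}\le1/2$ for all $t>0$. This contradicts (7.1), and Theorem 1.1 is proved. $\square$

## 8. Scattering outside a star-shaped obstacle.

By time reversal it suffices to treat $t\ge0$. Let the obstacle lie in $\{r<R\}$.

We first estimate $u$ near the obstacle. For integers $j\ge1$, put

$$\eta_j^2=\int_{\Omega\cap\{r<R+3\}}e(j,x)\,dx .$$

This is at most the energy in $\{r<R+4\}$ at any time in $[j-1,j]$. Hence $\sum\eta_j^2<\infty$ by (3.1).

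Multiply $u[j]$ by a cutoff equal to one on $\{r\le R+2\}$ and supported in $\{r<R+3\}$. By Poincaré's inequality, the resulting data have norm $O(\eta_j)$ in $\mathcal H$. For large $j$, parts (iii) and (iv) of Proposition 9.1 show that the $L^3L^6$ norm of $u$ over $[j,j+1]\times(\Omega\cap\{r<R+1\})$ is $O(\eta_j)$. Therefore

$$u\in L^3\big([0,\infty);L^6(\Omega\cap\{r<R+1\})\big).\tag{8.1}$$

Next choose $\chi\in C_0^\infty(\{r<R+1\})$ equal to one for $r\le R$. The function $w=(1-\chi)u$ satisfies, on all of $\mathbb R^4$,

$$\Box w=-(1-\chi)u^3+G,\qquad G=2\nabla\chi\cdot\nabla u+(\Delta\chi)u .$$

By (3.1), $G\in L^2([0,\infty)\times\mathbb R^4)$. For any interval $I=[T,T']$ we have

$$\|w\|_{L^{5/2}(I;L^{20/3})}\lesssim\|w'(T)\|_2+\|u^3\|_{L^1(I;L^2)}+\|G\|_{L^2(I;L^2)}.\tag{8.2}$$

For the first two terms this is a Strichartz estimate in $\mathbb R^4$ [13]. For $G$, which has fixed compact spatial support, it follows as in [19]. One combines the homogeneous Strichartz estimate with the dual of

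$$\|e^{it|D|}f\|_{L^2(\mathbb R\times\{r<R+1\})}\lesssim\|f\|_2,$$

and applies the Christ–Kiselev lemma.

Hölder's inequality gives $\|w\|_{L^3L^6}\le\|w\|_{L^{5/2}L^{20/3}}^{5/6}\|w\|_{L^\infty L^4}^{1/6}$. Combining this with (8.1), (8.2) and Proposition 3.2, we obtain

$$\|u\|_{S([T,T'])}\le\epsilon(T)\big(1+\|u\|_{S([T,T'])}^3\big)^{5/6},$$

where $\epsilon(T)$ does not depend on $T'$ and tends to zero as $T\to\infty$. For large $T$, continuity in $T'$ shows that $\|u\|_{S([T,\infty))}\le1$.

Thus $u^3\in L^1([0,\infty);L^2)$. The linear Dirichlet evolution is unitary for the norm $(\|\nabla f\|_2^2+\|g\|_2^2)^{1/2}$, which is equivalent to that of $\mathcal H$. The Duhamel integral therefore converges at $t=\infty$, and this yields $u_+$. Theorem 1.2 is proved. $\square$

## 9. Local existence.

The linear energy inequality and (1.2) give

$$\sup_{t\in I}\|u[t]\|_{\mathcal H}+\|u\|_{S(I)}\lesssim\|u[t_0]\|_{\mathcal H}+\|\Box u\|_{L^1(I;L^2)},\qquad t_0\in I,\quad|I|\le1.\tag{9.1}$$

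We record the usual consequences; compare [3].

**Proposition 9.1.**

(i) *For data in $\mathcal H$, the problem (1.1) has a unique solution on a maximal open interval containing $0$.*

(ii) *If an endpoint of that interval is finite, the $S$ norm is infinite on every subinterval ending there.*

(iii) *If the data are small, the solution exists on $[0,1]$ and $\|u\|_{S([0,1])}\lesssim\|u[0]\|_{\mathcal H}$.*

(iv) *Two solutions whose data agree for $r<R$ agree in the cone $\Lambda=\{0\le t<R-r\}$.*

**Proof.** We have

$$\|u^3-v^3\|_{L^1L^2}\lesssim\big(\|u\|_S^2+\|v\|_S^2\big)\|u-v\|_S .$$

By (9.1), the Duhamel map is therefore a contraction on a small ball of $S(I)$ whenever the linear solution is small in $S(I)$. This is the case if $I$ is short or if the data are small. The same inequality, applied on successive short intervals, gives uniqueness. This proves (i) and (iii).

If the $S$ norm is finite up to a finite endpoint, then $u^3\in L^1L^2$ there. Hence $u[t]$ has a limit in $\mathcal H$, and the solution extends. This proves (ii).

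For (iv), linear finite propagation speed shows that on $\Lambda$ the difference $u-v$ equals the solution with zero data and forcing term $-\mathbf 1_\Lambda(u^3-v^3)$. The uniqueness argument then applies to $\mathbf 1_\Lambda(u-v)$. $\square$

Finally, we justify conservation of energy and the computations of Sections 2 and 3. Let $u$ be a solution on a compact interval $I$. Approximate its data in $\mathcal H$ by compactly supported $H^2\times H^1$ data compatible with the boundary condition. Approximate $-u^3$ in $L^1L^2$ by functions in $C_0^\infty(I\times\Omega)$.

The corresponding linear solutions $u_k$ are of class $H^2$ in space-time. By (9.1), they converge to $u$ in $C(I;\mathcal H)$ and in $S(I)$. In particular,

$$\Box u_k+u_k^3\to0\quad\text{in }L^1(I;L^2).$$

Each multiplier identity thus holds for $u_k$ with an error that tends to zero. The conclusions drawn from these identities are conservation and monotonicity of energies, the bound (2.5) with $\mathcal F(s,T)=\mathcal E_0(T)-\mathcal E_0(s)$, and the bound on the space-time integral in (3.1) over $[0,T]$. All of them involve only quantities that are continuous on $C(I;\mathcal H)$, so they pass to the limit.
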